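\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ham}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\vv}{\mathfrak{v}}
\DeclareMathOperator{\dv}{div}

\title{Almost Global Existence for Axisymmetric and Planar Water Drops in Sobolev Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves almost global existence in Sobolev spaces for an irrotational capillary drop near the sphere. For every $N$, axisymmetric data of size $\eps$ in a sufficiently high Sobolev space give a solution that exists and stays small for time $\eps^{-N}$. For the planar drop the same holds without any symmetry. The equation has exact resonances and no free parameter, and no non-resonance hypothesis is made. The proof combines a gap theorem for integral points on quadratic twists of an elliptic curve, a normal form for the action of the high modes, and a virial identity that bounds high Sobolev norms polynomially in time.
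\end{abstract}
\maketitle

\section{Introduction}
In this paper, we study how long a slightly perturbed water drop survives under zero gravity. The question was raised by Shao \cite{Sh1}. It motivated his para-differential calculus on compact Lie groups \cite{Sh2} and the local theory built on it \cite{Sh3}. We show that, for axisymmetric drops of finite regularity, the lifespan exceeds any prescribed power of the inverse amplitude.

\subsection{Oscillating Drops and Their Resonances}
Let $d\in\{1,2\}$, and let $\Sp$ be the unit sphere of $\mathbb{R}^{d+1}$, with gradient $\nabla$, Laplacian $\Delta$ and bilinear pairing $\la f,g\ra=\int_\Sp fg$. A perfect fluid of unit density and unit surface tension fills $\Omega_t=\{rx:x\in\Sp,\ 0\le r<\rho(t,x)\}$. Its velocity is the gradient of a harmonic function $\varphi$. We set
$$
\eta=\frac{\rho^{d+1}-1}{d+1},\qquad \phi=\varphi|_{r=\rho},\qquad \lambda=\sqrt{\rho^2+|\nabla\rho|^2},\qquad
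G(\eta)\phi=\big(r^d\partial_r\varphi-r^{d-2}\nabla\rho\cdot\nabla_x\varphi\big)\big|_{r=\rho}.
$$
With $\mathcal{H}(\eta)$ the sum of the principal curvatures, the motion is governed by
\begin{equation}\label{EQ}\tag{EQ}
\partial_t\eta=G(\eta)\phi,\qquad
\partial_t\phi=-\frac{|\nabla\phi|^2}{2\rho^2}+\frac{\big(\rho^{2-d}G(\eta)\phi+\nabla\rho\cdot\nabla\phi\big)^2}{2\rho^2\lambda^2}-\mathcal{H}(\eta)+\mathrm{const}(t).
\end{equation}
We normalize the volume so that $\eta$ has mean zero, and choose the constant so that $\phi$ has mean zero. The system is Hamiltonian in the canonical variables $u=(\eta,\phi)$ (see \cite{BG,BJL,LS}), with
$$
\Ham(u)=\int_\Sp(\rho^{d-1}\lambda-1)+\frac12\la G(\eta)\phi,\phi\ra .
$$
We call $u$ \emph{centered} if the center of mass is at the origin and the total momentum vanishes. This property is preserved by the flow, and it can be arranged by a Galilean change of frame.

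Let $\Pi_n$ be the projection onto spherical harmonics of degree $n$. Our phase spaces $\X^\sigma$ consist of the mean zero pairs in $H^{\sigma+1}\times H^{\sigma+1/2}$, with norm
$$
\|(p,q)\|_\sigma^2=\sum_{n\ge1}n^{2\sigma}\Big(\max\{1,(n-1)(n+d)\}\|\Pi_np\|_{L^2}^2+n\|\Pi_nq\|_{L^2}^2\Big).
$$
Thus $\X^0$ is the energy space. The linearization of \eqref{EQ} oscillates with the Rayleigh frequencies
$$
\Lambda_n=\sqrt{n(n-1)(n+d)}.
$$
Radius, density and surface tension only rescale these numbers, so resonances cannot be removed by excluding parameters. Resonances do occur: for $d=2$ one has $\Lambda_8=2\Lambda_5$ and $\Lambda_{16}=2\Lambda_{10}$; see \cite{NB,Sh1}. In \cite{Sh1}, the Diophantine equations describing them are singled out as the obstruction to a normal form reduction.

\subsection{Long-time Existence for Water Waves on Compact Domains}
Local well-posedness for the drop is due to Beyer-G\"unther \cite{BG}, Coutand-Shkoller \cite{CS}, Shatah-Zeng \cite{SZ} and, at lower regularity, Shao \cite{Sh3}. Special global solutions, the rotating waves, were found in \cite{MW,BJL,LS}. We know of no published lifespan bound for Sobolev data beyond the scale $\eps^{-1}$ of the local theory.

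More is known over a flat torus. For a one-dimensional interface, Berti-Delort \cite{BD} and Berti-Maspero-Murgante \cite{BMM} reached the time $\eps^{-N}$ for \emph{almost every} surface tension. Without excluding parameters, the time $\eps^{-2}$ was reached with surface tension \cite{IT,BFF}, and $\eps^{-3}$ for pure gravity waves \cite{BFP}. For a two-dimensional interface, Ionescu-Pusateri \cite{IP} obtained $\eps^{-5/3+}$ and Feola-Montalto-Murgante \cite{FMM} obtained $\eps^{-2}$, again for almost every parameter. On spheres, Delort \cite{De} treated quasi-linear Klein-Gordon equations for almost every mass.

For semi-linear equations, Bernier-Faou-Gr\'ebert \cite{BFG} and Bambusi-Bernier-Gr\'ebert-Imekraz \cite{BBGI} showed that weak non-resonance conditions give almost global existence, if one accepts a loss of regularity. We borrow from them the splitting of the modes at a small negative power of $\eps$, and the idea of controlling the high modes as a whole. Their hypotheses fail for \eqref{EQ}, which is resonant and quasi-linear.

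\subsection{Main Results and Organization of the Paper}
For $d=2$, we call a function \emph{zonal} if it depends only on the polar angle $\theta\in[0,\pi]$. Zonal data describe axisymmetric drops. For $d=1$, we let $\theta\in\mathbb{R}/2\pi\mathbb{Z}$ be the angle and call \emph{every} function zonal.

\begin{theorem}\label{Main}
Let $d\in\{1,2\}$, $N\ge1$, $\sigma\ge50$ and $0<\kappa<1$. There are $s,\eps_0,C>0$ with the following property. If $u_0$ is centered and zonal, and $\|u_0\|_s\le\eps\le\eps_0$, then \eqref{EQ} has a unique solution $u\in C([-\eps^{-N},\eps^{-N}];\X^\sigma)$ with $u(0)=u_0$. On this interval,
$$
\|u(t)\|_0\le C\eps,\qquad \|u(t)\|_\sigma\le\eps^{1-\kappa}.
$$
\end{theorem}

The resonances are handled without using symmetry. The next theorem says that a general three-dimensional drop can leave the perturbative regime in polynomial time only through super-polynomial growth of a higher norm.

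\begin{theorem}\label{Cond}
Let $d,N,\sigma,\kappa$ be as above. There are $s,\eps_0>0$ with the following property. Let $\eps\le\eps_0$, $T\le\eps^{-N}$, and let $u\in C([0,T];\X^{\sigma+1})$ be a centered solution, not necessarily zonal. If $\|u(0)\|_s\le\eps$ and $\sup_{[0,T]}\|u\|_{\sigma+1}\le\eps^{-N}$, then $\sup_{[0,T]}\|u\|_\sigma\le\eps^{1-\kappa}$.
\end{theorem}

We do not prove Theorem \ref{Main} for non-axisymmetric drops in $\mathbb{R}^3$; there our result is the conditional Theorem \ref{Cond}. Also, $s$ grows with $N$, and we do not claim that the $\X^s$ norm stays small.

Section \ref{S2} collects estimates for the Hamiltonian. In Section \ref{S3} we address the arithmetic obstruction. A chain of resonances could carry energy from low to high frequencies. We do not classify the resonances; Theorem \ref{Gap} shows instead that every chain is interrupted after a polynomial distance. In Section \ref{S4} this produces a set of low modes whose complement has almost conserved total action, and Theorem \ref{Cond} follows. Conservation of action does not prevent a wave from drifting to ever higher frequency. In Section \ref{S5} we show that this drift is at most polynomial for zonal solutions, and we prove Theorem \ref{Main}.

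Sorting resonances by squarefree parts is classical in wave turbulence; see \cite{Ka}. Energies built from time derivatives were used for growth of Sobolev norms in \cite{PTV}. The mechanism of Section \ref{S5} is a nonlinear counterpart of adiabatic theory with increasing spectral gaps \cite{Ne}, and our virial identity replaces the arclength reparametrizations of \cite{AB,BD}.

\section{Preliminary: Hamiltonian of the Drop}\label{S2}
We write $J(p,q)=(q,-p)$, followed by removal of the means, and $\omega((p,q),(p',q'))=\int_\Sp(pq'-qp')$. The form $\omega$ puts $\X^\mu$ and $\X^{-3/2-\mu}$ in duality. The Hamiltonian field $V_P$ of a function $P$ is defined by $\omega(V_P,h)=dP[h]$. Then \eqref{EQ} reads $\partial_tu=F(u)$ with $F=V_\Ham$. Let $L=L(u)$ be the Hessian of $\Ham$, so that $dF=JL$. For $L_0=L(0)$ and $w=(p,q)\in\X^0$,
\begin{equation}\label{L0}
\la L_0w,w\ra=\|w\|_0^2-\|\Pi_1p\|_{L^2}^2 .
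\end{equation}
Spaces are complexified whenever we speak of holomorphic maps.

\subsection{Dirichlet-Neumann Operator}
Analyticity and tame estimates for $G$ are known \cite{BJL,BJL2}. We derive the version we need, since it has to allow more general coefficients.

Let $A=(a,Y,b)$ consist of a function, a vector field and a function on $\Sp$, possibly complex. On the cylinder $(-\infty,0)\times\Sp$, consider the symmetric bilinear form given by
$$
\mathcal{Q}_A(\Phi,\Phi)=\iint\big(a\Phi_\tau^2+2\Phi_\tau Y\Phi+b\nabla\Phi\cdot\nabla\Phi\big)e^{(d-1)\tau}\,d\tau\,dx .
$$
We regard $A$ as a matrix acting on $\mathsf{D}\Phi=(\Phi_\tau,\nabla\Phi)$, with $I=(1,0,1)$. For $A$ near $I$, let $\Phi$ be the critical point of $\mathcal{Q}_A$ with trace $\phi$ at $\tau=0$. Set
$$
G_A\phi=(a\Phi_\tau+Y\Phi)|_{\tau=0},\qquad \gamma=\sqrt{ab-Y\cdot Y}.
$$
The substitution $\Phi(\tau,x)=\varphi(e^\tau\rho(x)x)$ in the Dirichlet integral shows that
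\begin{equation}\label{Aeta}
G(\eta)=G_A\quad\text{for}\quad A=\big(\rho^{d-3}\lambda^2,\,-\rho^{d-2}\nabla\rho,\,\rho^{d-1}\big),\qquad\text{and then }\gamma=\rho^{d-1}.
\end{equation}

Let $\Y^\mu=L^2(e^{(d-1)\tau}d\tau;H^\mu)$. The map $\mathsf{E}\phi=\mathsf{D}\sum_ne^{n\tau}\Pi_n\phi$ is bounded from $H^{\mu+1/2}$ to $\Y^\mu$ for all real $\mu$. Hence its transpose $\mathsf{E}^t$ is bounded from $\Y^\mu$ to $H^{\mu-1/2}$. Let $\mathsf{P}$ be the orthogonal projection of $\Y^0$ onto the gradients of functions vanishing at $\tau=0$. It commutes with rotations, so it is bounded on every $\Y^\mu$. The Euler-Lagrange equation $\mathsf{P}A\mathsf{D}\Phi=0$ gives
$$
\mathsf{D}\Phi=\big(1+\mathsf{P}(A-I)\big)^{-1}\mathsf{E}\phi,\qquad G_A\phi=\mathsf{E}^tA\mathsf{D}\Phi .
$$
We sum the Neumann series, using the tame product estimate in $x$. It follows that $G_A:H^{1/2}\to H^{-1/2}$ is bounded and holomorphic in $A$ near $I$. Moreover, for $\mu\ge2$ and $\|A-I\|_{H^2}$ small depending on $\mu$,
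\begin{equation}\label{TameG}
\|\mathsf{D}\Phi\|_{\Y^\mu}+\|G_A\phi\|_{H^{\mu-1/2}}\lesssim_\mu\|\phi\|_{H^{\mu+1/2}}+\|A-I\|_{H^\mu}\|\phi\|_{H^{5/2}},
\end{equation}
with holomorphic dependence in these spaces as well.

\subsection{Multilinear Estimates}
We use the functions
$$
B=\frac{\rho^{2-d}G(\eta)\phi+\nabla\rho\cdot\nabla\phi}{\lambda^2}=\partial_r\varphi|_{r=\rho},\qquad
\bb=\frac{B}{\rho^{d}},\qquad \vv=\frac{\nabla\phi-B\nabla\rho}{\rho^2}.
$$

\begin{proposition}\label{Multi}
(1) For any pair $w=(p,q)$, with $\psi=q-\bb p$, we have
\begin{equation}\label{Hess}
\la L(u)w,w\ra=\int_\Sp\big(S\nabla p\cdot\nabla p+\mathfrak{c}p^2+2p\,\vv\cdot\nabla\psi\big)+\la G(\eta)\psi,\psi\ra .
\end{equation}
Here $S$ is the Hessian of $\rho^{d-1}\lambda$ with respect to $\nabla\eta$. The coefficients $S,\mathfrak{c},\bb,\vv$ are bounded holomorphic $C^4$-valued functions on a ball around $0$ in $\X^{10}$.

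(2) Write the Taylor series of $F$ as $\sum_{l\ge1}F_l(u,\dots,u)$ with $F_l$ symmetric and $l$-linear. Then
\begin{align}
\|F_l(v_1,\dots,v_l)\|_{\mu-3/2}&\le C_\mu^l\sum_i\|v_i\|_\mu\prod_{h\ne i}\|v_h\|_{10}, &&\mu\ge10,\label{T}\\
\|F_l(v_1,\dots,v_l)\|_{\mu-3/2}&\le C^l\|v_1\|_\mu\prod_{h\ge2}\|v_h\|_{10}, &&0\le\mu\le10.\label{Lw}
\end{align}
\end{proposition}
\begin{proof}
By \eqref{Aeta} and \eqref{TameG}, $\|G(\eta)\phi\|_{H^{\mu-1/2}}\lesssim\|u\|_\mu$ for $\mu\ge10$ and complex $u$ with $\|u\|_{10}<\delta_\mu$. The second component of $F$ is, up to its mean, an analytic function of $\eta,\nabla\eta,\nabla^2\eta,\nabla\phi,G(\eta)\phi$. So $F$ is holomorphic on this subset of $\X^\mu$, and $\|F(u)\|_{\mu-3/2}\lesssim\|u\|_\mu$. Apply Cauchy's formula to $F(\sum z_iv_i/\|v_i\|_{10})$ on the torus $|z_i|=\delta_\mu/2l$. This gives \eqref{T}.

For (1), vary $\eta$ by $p$ while keeping the harmonic function $\varphi$ fixed. Then $\phi$ varies by $\bb p$, and Laplace's equation shows that $G(\eta)\phi$ varies by $-\dv(p\vv)$. This is the shape derivative formula (cf. \cite{BJL})
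$$
dG(\eta)[p]\phi=-G(\eta)(\bb p)-\dv(p\vv).
$$
The computation applies when $\varphi$ is harmonic across the boundary, and the general case follows by dilating $\varphi$.

The $\eta$-gradient of the kinetic energy is $(|\nabla\phi|^2-\lambda^2B^2)/2\rho^2$. This is a local function of $\eta,\nabla\eta,\nabla\phi,G(\eta)\phi$, and its derivative in the last argument is $-\bb$. The Hessian of the kinetic energy is therefore
$$
\la Gq,q\ra-2\la Gq,\bb p\ra+\la G(\bb p),\bb p\ra+2\int p\,\vv\cdot\nabla q
$$
plus integrals of $p^2$ and $p\nabla p$ against coefficients. Add the Hessian of the area, and integrate the terms containing $p\nabla p$ by parts. This gives \eqref{Hess} for real $u$, hence for complex $u$ by analytic continuation.

By (1), $dF(u):\X^\mu\to\X^{\mu-3/2}$ is bounded and holomorphic in $u\in\X^{10}$ for $\mu=0$. We already know this for $\mu=10$. Cauchy's formula and interpolation give \eqref{Lw}.
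\end{proof}

In particular, $\Ham(u)=\frac12\la L_0u,u\ra+O(\|u\|_{10}\|u\|_0^2)$. For a centered drop, $\int x\rho^{d+2}=0$, so $\|\Pi_1\eta\|_{L^2}\lesssim\|\eta\|_{L^2}^2$. By \eqref{L0} and conservation of $\Ham$, there is $\delta_0>0$ such that centered solutions satisfy
\begin{equation}\label{Energy}
\|u(t)\|_0\le C\|u(0)\|_0\qquad\text{as long as }\|u\|_{10}\le\delta_0.
\end{equation}

\subsection{Zonal Coefficients}
A vector field on $\Sp$ is zonal if it has the form $\xi(\theta)\partial_\theta$. We call $A$ zonal if its three entries are. On zonal functions, $G_A$ is then a multiple of $|\nabla|=\sqrt{-\Delta}$ to leading order. The proof is the usual factorization of the elliptic operator, as in \cite{ABZ,Sh3}.

\begin{lemma}\label{Zonal}
Let $A,A',\phi$ be zonal, with $\|A-I\|_{H^4}$ small. Let $\gamma'$ be the derivative of $\gamma$ in the direction $A'$. Then
\begin{align}
\|G_A\phi-\gamma|\nabla|\phi\|_{H^{1/2}}&\lesssim\|\phi\|_{H^{1/2}},\label{Z1}\\
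\big|\mathcal{Q}_{A'}(\Phi,\Phi)-\la\gamma'|\nabla|\phi,\phi\ra\big|&\lesssim\|A'\|_{H^4}\|\phi\|_{H^{1/2}}\|\phi\|_{H^{-1/2}}.\label{Z2}
\end{align}
\end{lemma}
\begin{proof}
We may take $\phi$ smooth. The extension $\Phi$ is zonal and satisfies $a\Phi_{\tau\tau}+2Y\Phi_\tau+b\Delta\Phi=O(|\mathsf{D}\Phi|)$. Write $Y=y\partial_\theta$. On zonal functions,
$$
Y^2=y^2\Delta+\big(yy_\theta-(d-1)y^2\cot\theta\big)\partial_\theta .
$$
The last coefficient is bounded, because $y$ vanishes at the poles when $d=2$.

Calder\'on's estimate (see \cite[\S3.6]{Ta}) states that $[|\nabla|,g]$ is bounded on $L^2$, with norm $O(\|g\|_{C^1})$. The field $Y$ is a combination, with $C^1$ coefficients, of rotation fields, and these commute with $|\nabla|$. So $\|[|\nabla|,Y]\Phi\|_{L^2_x}\lesssim\|\nabla\Phi\|_{L^2_x}$. Put $W=(a\partial_\tau+Y-\gamma|\nabla|)\Phi$. Since $y^2+\gamma^2=ab$, we obtain
$$
(a\partial_\tau+Y+\gamma|\nabla|)W=a\big(a\Phi_{\tau\tau}+2Y\Phi_\tau+b\Delta\Phi\big)+g_0=g,
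$$
where $g_0$ and $g$ are bounded in $L^2_x$ by $C\|\mathsf{D}\Phi\|_{L^2_x}$.

Multiply $W$ by a cut-off in $\tau$, equal to $1$ near $0$ and vanishing for $\tau\le-1$, and call the result $\tilde W$. In the $L^2$ norm of the cylinder,
$$
\|(\partial_\tau+|\nabla|)\tilde W\|\lesssim\|\phi\|_{H^{1/2}}+\|A-I\|_{L^\infty}\|\nabla\tilde W\| .
$$
The Hermitian product of $(\partial_\tau+|\nabla|)\tilde W$ with $|\nabla|\tilde W$ has real part $\frac12\||\nabla|^{1/2}W(0)\|_{L^2}^2+\|\nabla\tilde W\|^2$. Hence $\||\nabla|^{1/2}W(0)\|_{L^2}\lesssim\|\phi\|_{H^{1/2}}$. We also know that $W(0)=G_A\phi-\gamma|\nabla|\phi$ is bounded in $H^{-1/2}$ by $C\|\phi\|_{H^{1/2}}$. This proves \eqref{Z1}.

Since $\Phi$ is critical, $\mathcal{Q}_{A'}(\Phi,\Phi)$ is the derivative of $\la G_{A+zA'}\phi,\phi\ra$ at $z=0$. As \eqref{Z1} holds for complex coefficients, \eqref{Z2} follows from Cauchy's estimate in $z$.
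\end{proof}

\section{Arithmetic of the Rayleigh Frequencies}\label{S3}
\subsection{Gaps between Integral Points}
Put $f(x)=x(x-1)(x+d)$. For a positive squarefree integer $c$, let
$$
\mathcal{C}_c=\{n\ge2:\ f(n)=cy^2\text{ for some }y\in\mathbb{Z}\}.
$$
These classes partition the integers $n\ge2$. Square roots of distinct squarefree integers are linearly independent over $\mathbb{Q}$, so every resonance splits into resonances within single classes.

We need each class to skip a whole interval $(x,Rx]$, at a height polynomial in $c$. Bounds on the number of integral points that are exponential in the rank, such as \cite{Ch}, are too weak for this. We count only a lacunary subsequence of the points, whose subset sums are distinct. The count of rational points of bounded height used below is standard; see for example \cite{BZ}.

\begin{theorem}\label{Gap}
For every $R\ge9$ there is $\alpha>1$ such that the following holds for all sufficiently large $K_0$. For every squarefree $c\le f(K_0)$, there is $K_c\in[K_0,K_0^\alpha]$ with $\mathcal{C}_c\cap(K_c,RK_c]=\emptyset$.
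\end{theorem}
\begin{proof}
Let $E$ be the fixed elliptic curve $y^2=f(x)$. Let $\Gamma_c$ consist of the origin and the points $(x,y\sqrt c)\in E$ with $x,y\in\mathbb{Q}$. This is a group, isomorphic to the group of rational points of $y^2=x(x-c)(x+dc)$. It contains $P_n=(n,\Lambda_n)$ for all $n\in\mathcal{C}_c$. We use four classical facts; the first three are in \cite[Chapters VIII and X]{Si}.

(i) By complete $2$-descent, $\Gamma_c$ has finite rank $\varrho\le2+2\#\{\text{primes dividing }6c\}$. Hence $\varrho\le C\log K_0/\log\log K_0$, with $C$ absolute.

(ii) The canonical height $\hat h$ of $E$ is a positive definite quadratic form on $\Gamma_c\otimes\mathbb{R}$, and $\hat h(P_n)\le\log n+C$.

(iii) By Northcott's theorem, $E$ has only a finite number $N_0$ of points of degree at most $2$ over $\mathbb{Q}$ with $\hat h\le1$.

(iv) The identity component of $E(\mathbb{R})$ is isomorphic to $\mathbb{R}/\varpi\mathbb{Z}$ for some $\varpi>0$. The isomorphism sends $P_n$ to $z_n=\int_n^\infty f(x)^{-1/2}dx$, and $z_n\sim2n^{-1/2}$.

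Write $|P|=\hat h(P)^{1/2}$. By comparing volumes, a maximal $1$-separated subset of $\{P\in\Gamma_c:|P|\le t\}$ has at most $(1+2t)^\varrho$ elements. So (iii) gives
\begin{equation}\label{Count}
\#\{P\in\Gamma_c:|P|\le t\}\le N_0(1+2t)^\varrho .
\end{equation}

Suppose that $K_c$ does not exist, and put $m=\lfloor(\alpha-1)\log K_0/(2\log R)\rfloor$. We can then choose
$$
n_j\in\mathcal{C}_c\cap(R^{2j}K_0,R^{2j+1}K_0],\qquad 0\le j<m .
$$
We have $n_j\le K_0^\alpha$ and $n_{j+1}>9n_j$. For large $K_0$, (iv) gives $z_{n_{j+1}}\le z_{n_j}/2$ and $2z_{n_0}<\varpi$. The $2^m$ subset sums of the $z_{n_j}$ are therefore distinct modulo $\varpi$, and so the $2^m$ subset sums of the $P_{n_j}$ are distinct points of $\Gamma_c$. By (ii) and \eqref{Count},
$$
2^m\le N_0\Big(1+2m\sqrt{\alpha\log K_0+C}\Big)^{\varrho}.
$$
Fix $\alpha$ and let $K_0$ be large. The logarithm of the bracket is then at most $2\log\log K_0$. By (i), $m\le C'\log K_0$ with $C'$ independent of $\alpha$. This contradicts the definition of $m$ if $\alpha>2+2C'\log R$.
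\end{proof}

\subsection{Low Modes and Small Divisors}
Fix an integer $r\ge9$ and apply Theorem \ref{Gap} with $R=r$. Put $K=K_0^\alpha$, and define the set of \emph{low modes}
$$
\mathcal{L}=\{1\}\cup\bigcup_{c\le f(K_0)}\big(\mathcal{C}_c\cap[2,K_c]\big).
$$
It contains every positive integer up to $K_0$, and it is contained in $[1,K]$. The other positive integers are the \emph{high modes}.

\begin{proposition}\label{Div}
There is $C=C(r)$ with the following property. If $n,n'$ are high modes, and $\vartheta=\sum_{i\le j}\pm\Lambda_{m_i}$ with $j\le r$ and $m_i\in\mathcal{L}$, then
$$
|\Lambda_n+\vartheta|\ge K^{-C}\Lambda_n,\qquad |\Lambda_n+\Lambda_{n'}+\vartheta|\ge K^{-C}(\Lambda_n+\Lambda_{n'}).
$$
\end{proposition}
\begin{proof}
Let $n\in\mathcal{C}_c$. If some $m_i$ lies in $\mathcal{C}_c$, then $n>rK_c\ge rm_i$. Since $\Lambda_n/n$ increases with $n$, this gives $\Lambda_{m_i}<\Lambda_n/r$. So in both sums the coefficient of $\sqrt c$ is positive, and neither sum vanishes.

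If one of the high modes in the sum exceeds $2rK$, its frequency is at least $2|\vartheta|$, and the estimate is clear. Otherwise the sum is a nonzero algebraic integer of degree at most $2^{r+2}$, all of whose conjugates are $O_r(K^{3/2})$. The product of the conjugates has modulus at least $1$, which gives the estimate.
\end{proof}

Nothing is claimed about $\Lambda_n-\Lambda_{n'}+\vartheta$, or about resonances among low modes. Neither will be needed.

\section{Normal Form for the Action of High Modes}\label{S4}
No symmetry of the solution is assumed in this section. We prove the following.

\begin{theorem}\label{Action}
Given $N,M\ge1$ and $\kappa>0$, there are $s,\eps_0,C>0$ with the following property. Let $\eps\le\eps_0$, $T\le\eps^{-N}$, and let $u\in C([0,T];\X^{50})$ be a centered solution with $\|u(0)\|_s\le\eps$ and $\sup_{[0,T]}\|u\|_{50}\le\delta_0$. Then
$$
\sup_{[0,T]}\|\Pi_{>\eps^{-\kappa}}u\|_{-3/4}\le C\eps^M .
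$$
\end{theorem}

We first construct the change of variables. In the next two subsections, $r,K_0,K,\mathcal{L}$ are as in Section \ref{S3}, and $C$ depends only on $r$.

\subsection{Homological Equation}
For $n\ge2$, the pairs of degree $n$ split orthogonally into two eigenspaces of $JL_0$, with eigenvalues $\pm i\Lambda_n$. On pairs of degree $1$, $(JL_0)^2=0$. Write $v=y+z$, where $y$ contains the low modes, and split $z=z^++z^-$ according to the sign of the eigenvalue. The action of the high modes is
$$
\mathcal{N}(v)=\frac12\sum_{n\notin\mathcal{L}}\Lambda_n^{-1}\la L_0\Pi_nv,\Pi_nv\ra,\qquad V_{\mathcal{N}}=iz^+-iz^- .
$$
For real $v$, we have $\mathcal{N}(v)\simeq\|z\|_{-3/4}^2$. If a polynomial $P$ has bidegree $(k_+,k_-)$ in $(z^+,z^-)$, then $dP[V_\mathcal{N}]=i(k_+-k_-)P$. For general $P$, let $P^\flat$ be the sum of its components of bidegrees $(1,0)$, $(0,1)$, $(2,0)$ and $(0,2)$. These are the only terms we remove.

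We rely on spectral localization, in the form given by the decomposition of tensor products of representations of $\mathrm{SO}(d+1)$ (cf. \cite[Section 2]{Sh2}). A rotation invariant multilinear form vanishes on spherical harmonics if one degree exceeds the sum of the others. Likewise, an equivariant multilinear map produces no degree larger than the sum of the degrees of its arguments.

Let $\mathcal{P}_j$, for $j\ge2$, be the space of real, rotation invariant, homogeneous polynomials of degree $j$ whose symmetric $j$-linear form satisfies
$$
|P(v_1,\dots,v_j)|\le\|P\|\,\|v_1\|_0\|v_2\|_0\prod_{h\ge3}\|v_h\|_{10}.
$$
By \eqref{Lw} with $\mu=0$, the Taylor term $\Ham_j$ of $\Ham$ belongs to $\mathcal{P}_j$.

\begin{lemma}\label{Homol}
Let $3\le j\le r$ and $P\in\mathcal{P}_j$, with $\|P\|\le K^C$. There is a real invariant homogeneous polynomial $\chi$ of degree $j$ such that $d\chi(v)[JL_0v]=P^\flat(v)$ and
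\begin{equation}\label{Vchi}
\|V_\chi(v_1,\dots,v_{j-1})\|_\mu\le K^{C'}\sum_i\|v_i\|_\mu\prod_{h\ne i}\|v_h\|_{-3/4},\qquad -\tfrac34\le\mu\le50 .
\end{equation}
Moreover, $P'\mapsto dP'[V_\chi]$ maps $\mathcal{P}_l$ to $\mathcal{P}_{l+j-2}$ with norm at most $K^{C'}$, for $2\le l\le r$. Here $C'$ depends only on $C$ and $r$.
\end{lemma}
\begin{proof}
Split the multilinear form of $P^\flat$ into blocks, by restricting each argument to one of the eigenspaces above or to degree $1$. A block has one or two high arguments. On the low arguments, all our norms are equivalent up to powers of $K$. So each block is bounded on $\X^0$ by a power of $K$.

On a block, the operator $\chi\mapsto d\chi[JL_0v]$ acts as $\pm i\beta+\mathcal{D}$. Here $\beta$ is one of the sums in Proposition \ref{Div}, and $\mathcal{D}$ comes from the arguments of degree $1$. We have $\|\mathcal{D}\|\le r$ and $\mathcal{D}^{r+1}=0$. We invert by a finite Neumann series, which defines $\chi$; it is real and invariant by uniqueness of the solution on each block. A block of $\chi$ with high arguments of degrees $n,n'$ is bounded on $\X^0$ by $K^{C'}(\Lambda_n+\Lambda_{n'})^{-1}$. A block with one high argument is bounded by $K^{C'}$.

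By spectral localization, $|n-n'|\le rK$ in the first case, and the high degree is at most $rK$ in the second. There are at most $(2K)^r$ choices for the low arguments. Since $\Lambda_n\simeq n^{3/2}$, Schur's test shows that the part of $\chi$ quadratic in $z$ is bounded on $\X^\mu\times\X^{-3/2-\mu}$ in its two high arguments, with norm a power of $K$. All other components of $V_\chi$ have output of degree at most $rK$ and are bounded on $\X^{-3/4}$ by a power of $K$. This proves \eqref{Vchi}.

The form of $dP'[V_\chi]$ is a combination of terms $P'(V_\chi(\cdots),\cdots)$. Two arguments are to be measured in $\X^0$. If neither enters $V_\chi$, use \eqref{Vchi} with $\mu=10$. Otherwise use it with $\mu=0$. In both cases, at most two arguments of $P'$ are measured in $\X^0$.
\end{proof}

The division by $\Lambda_n+\Lambda_{n'}$ gains exactly the $3/2$ derivatives carried by the Hessian. This is why $V_\chi$ is bounded although \eqref{EQ} is quasi-linear.

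\subsection{Change of Variables}
\begin{proposition}\label{NF}
There are a radius $\mathsf{r}=K^{-C}$ and mutually inverse, real, equivariant, symplectic maps $\Psi^{\pm1}$, holomorphic on $\{\|v\|_{-3/4}<\mathsf{r}\}$, with the following properties.

(1) They are $2$-Lipschitz in $\X^{-3/4}$. For $-3/4\le\mu\le50$, they are holomorphic in $\X^\mu$ and satisfy $\|\Psi^{\pm1}(v)\|_\mu\le2\|v\|_\mu$.

(2) The function $g=d(\Ham\circ\Psi)[V_\mathcal{N}]$ satisfies
$$
|g(v)|\le C\big(\|v\|_{10}/\mathsf{r}\big)^{r+1}+C\big(\|z\|_{10}/\mathsf{r}\big)^3\qquad\text{for }\|v\|_{10}\le\mathsf{r}/8 .
$$
\end{proposition}
\begin{proof}
We treat $j=3,\dots,r$ in turn. Suppose that the Taylor terms of degree $l\le r$ of the current Hamiltonian lie in $\mathcal{P}_l$ with norms at most $K^C$, and that those of degree less than $j$ have no $\flat$ part. Apply Lemma \ref{Homol} to the term $P$ of degree $j$, and compose with the time one flow of $V_\chi$.

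The new Taylor terms are given by the Lie series. By the last assertion of the lemma, they satisfy bounds of the same type. Terms of degree less than $j$ are unchanged. The term of degree $j$ becomes
$$
P+d\Ham_2[V_\chi]=P-d\chi[JL_0v]=P-P^\flat .
$$
Let $\Psi$ be the composition of these flows. By \eqref{Vchi} and Gronwall's inequality, (1) holds on a ball of radius $\mathsf{r}=K^{-C}$, for $C$ large.

The function $\Ham\circ\Psi$ is holomorphic and bounded by a constant on $\{\|v\|_{10}<\mathsf{r}\}$. By Cauchy's estimate, so is $g$ on the ball of half that radius. By construction, the Taylor polynomial of $g$ of degree $r$ contains only terms of degree at least $3$ in $z$. Apply Cauchy's estimates to this polynomial in the variable $z$, and to the Taylor remainder in the variable $v$. This gives (2).
\end{proof}

\subsection{Almost Conservation of the Action}
\begin{proof}[Proof of Theorem \ref{Action}]
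We may assume that $M$ is an integer and $M\ge4N+8$. Take $r=6M$. Next take $K_0=\eps^{-\iota}$, with $\iota>0$ so small that $\mathsf{r}\ge\eps^{1/4}$ and $rK\le\eps^{-\kappa}$ for small $\eps$. Finally take $s\ge\max(50,M/\iota)$.

By \eqref{Energy} and interpolation, $\|u\|_{10}\le\|u\|_0^{4/5}\|u\|_{50}^{1/5}\le C\eps^{4/5}$. So $v=\Psi^{-1}(u)=y+z$ is defined on $[0,T]$, with $\|v\|_{10}/\mathsf{r}\le\eps^{1/2}$ and $\|v\|_{50}\le2\delta_0$.

Let us estimate $z(0)$. Put $u'=\Pi_{\le K_0/r}u(0)$, so that $\|u(0)-u'\|_{-3/4}\le C\eps^{M+1}$. By spectral localization, the Taylor polynomial of $\Psi^{-1}$ of degree $r$, evaluated at $u'$, contains only degrees up to $K_0$. It therefore has no high modes. The Taylor remainder is $O((\eps/\mathsf{r})^{r+1})$ in $\X^{-3/4}$. Hence $\mathcal{N}(v(0))\le C\eps^{2M+2}$.

Since $\Psi$ is symplectic, $\omega(\partial_tv,h)=d(\Ham\circ\Psi)[h]$ for all $h\in\X^{10}$. Thus $\frac{d}{dt}\mathcal{N}(v)=-g(v)$. Interpolating between $\X^{-3/4}$ and $\X^{50}$ gives $\|z\|_{10}\le C\mathcal{N}^{3/8}$. As long as $\mathcal{N}\le\eps^{2M}$, Proposition \ref{NF} yields
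$$
\Big|\frac{d\mathcal{N}}{dt}\Big|\le C\eps^{3M}+C\eps^{-3/4}\mathcal{N}^{9/8}\le C\eps^{2M+N+1}.
$$
Since $T\le\eps^{-N}$, a continuity argument gives $\mathcal{N}\le\eps^{2M}$ on $[0,T]$.

It follows that $\|u-\Psi(y)\|_{-3/4}\le C\eps^M$. The Taylor polynomial of $\Psi$ of degree $r$, evaluated at $y$, contains only degrees up to $rK\le\eps^{-\kappa}$. The Taylor remainder is $O(\eps^{3M})$ in $\X^{-3/4}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cond}]
Apply Theorem \ref{Action} with $M=(N+2)(\sigma+2)$, and with $\kappa'=\kappa/2\sigma$ in place of $\kappa$. As long as $\|u\|_{50}\le\delta_0$, interpolation between $\X^{-3/4}$ and $\X^{\sigma+1}$ gives
$$
\|\Pi_{>\eps^{-\kappa'}}u\|_\sigma\le C\eps^{M/(\sigma+2)-N}=C\eps^2 .
$$
By \eqref{Energy}, $\|\Pi_{\le\eps^{-\kappa'}}u\|_\sigma\le C\eps^{1-\kappa/2}$. So $\|u\|_\sigma\le\eps^{1-\kappa}<\delta_0$ for small $\eps$, and a continuity argument covers all of $[0,T]$.
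\end{proof}

\section{Polynomial Growth of High Sobolev Norms}\label{S5}
Fix $\sigma\ge50$ and an integer $m$ with $s_1:=3m/2\ge2\sigma$. The basic energy estimate allows exponential growth of $\|u\|_{s_1}$. For zonal solutions we improve it as follows.

\begin{theorem}\label{Growth}
For every sufficiently small $\delta>0$ there is $C$, independent of $T$, with the following property. If $u\in C([0,T];\X^{s_1+6})$ is a zonal solution with $\sup_{[0,T]}\|u\|_\sigma\le\delta$ and $\|u(0)\|_{s_1}\le1$, then
$$
\|u(t)\|_\mu\le C(1+t)^{2(\mu-\sigma)},\qquad\sigma\le\mu\le s_1 .
$$
\end{theorem}

\subsection{Time Derivatives and Energy}
This subsection uses no symmetry. It applies to solutions of \eqref{EQ} with the regularity above and with $\|u\|_\sigma\le\delta$. It also applies, uniformly in $l$, to solutions of the Galerkin systems $\partial_tu=\Pi_{\le l}F(u)$, $u=\Pi_{\le l}u$, with $\|u\|_\sigma\le\delta$; one only has to replace $J$ by $\Pi_{\le l}J$. Dots denote time derivatives. Set
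$$
w_j=\partial_t^ju,\qquad D=s_1-\sigma,\qquad \Theta=\max\{1,\|u\|_{s_1}/\delta\}^{1/D}.
$$
By interpolation, $\|u\|_\mu\le\delta\Theta^{(\mu-\sigma)_+}$ for all $\mu\le s_1$.

\begin{lemma}\label{Time}
For $1\le j\le m$ and $-3/2\le\mu\le s_1-3j/2$,
$$
\|w_j\|_\mu\le C\delta\,\Theta^{(\mu+3j/2-\sigma)_+},\qquad
\|w_j-JL_0w_{j-1}\|_\mu\le C\delta^2\Theta^{(\mu+3j/2-\sigma)_+},
$$
with $C$ independent of small $\delta$. Moreover,
\begin{equation}\label{wm}
\dot w_m=J\big(Lw_m+m\dot Lw_{m-1}\big)+R,\qquad\|R\|_0\le C\Theta^{D-3/2}.
\end{equation}
\end{lemma}
\begin{proof}
We argue by induction on $j$. The derivative $\partial_t^iF(u)$ is a sum of terms $F_k(w_{j_1},\dots,w_{j_k})$ with $j_1\ge\dots\ge j_k\ge0$ and $\sum j_h=i$. For each $k$ there are $k^i$ such terms, and at most $i$ arguments of a term differ from $u$. We estimate a term in $\X^{\mu'-3/2}$, where $\mu'\ge0$, and we keep track of the power of $\Theta$.

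If $\mu'\ge10$, we use \eqref{T}. Since $10\le\sigma$, the resulting power is at most $(\mu'+3i/2-\sigma)_+$.

If $\mu'<10$, we use \eqref{Lw}. This is allowed, since $10+3j_h/2\le10+s_1/2\le s_1$ for $h\ge2$ and $i\le m$. The power is
$$
(\mu'+\tfrac32j_1-\sigma)_++\sum_{h\ge2}(10+\tfrac32j_h-\sigma)_+ .
$$
If the sum over $h\ge2$ is nonzero, then $10+3j_1/2>\sigma$ as well, and the total is at most $3i/2+20-2\sigma$. In all cases the power is at most
\begin{equation}\label{Power}
\max\big\{(\mu'+\tfrac32j_1-\sigma)_+,\ \tfrac32i-\sigma-2\big\}.
\end{equation}

Each term also carries a factor $\delta^k$, so the sum over $k$ converges for small $\delta$. Take $i=j-1$ and $\mu'=\mu+3/2$. The term $k=1$ is $JL_0w_{j-1}$, and the first two estimates follow.

Now take $i=m$. The terms with $j_1=m$ sum to $JLw_m$, and those with $j_1=m-1$ sum to $mJ\dot Lw_{m-1}$. For the others, \eqref{Power} with $\mu'=3/2$ and $j_1\le m-2$ is at most $D-3/2$.
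\end{proof}

Write $w=w_m$. Telescoping the second estimate gives $\|w-(JL_0)^mu\|_0\le C\delta^2\Theta^D$. Also, $\|(JL_0)^mu\|_0\simeq\|u-\Pi_1u\|_{s_1}$. We fix $\delta$ small, and from now on let constants depend on it. Then $\|w\|_0\simeq\Theta^D$ when $\Theta$ is large, and
\begin{equation}\label{Sizes}
\|w\|_0+\|\dot w-JLw\|_0\lesssim\Theta^D,\qquad\|w\|_{-1/2}\lesssim\Theta^{D-1/2},\qquad\|w_{m-1}\|_0\lesssim\Theta^{D-3/2}.
\end{equation}
The forms $\dot L$ and $\ddot L$ are bounded on $\X^0$, because $w_1$ and $w_2$ are bounded in $\X^{10}$. Define
$$
Q=\la Lw,w\ra+2m\la\dot Lw_{m-1},w\ra .
$$
By \eqref{L0}, \eqref{Sizes} and the bound $L-L_0=O(\delta)$ on $\X^0$, we have $Q+C_0\simeq\Theta^{2D}$ for a large constant $C_0$. Put $Z=Lw+m\dot Lw_{m-1}$. Since $\la Z,JZ\ra=0$, equation \eqref{wm} gives
\begin{equation}\label{Qdot}
\begin{aligned}
\dot Q&=(2m+1)\la\dot Lw,w\ra+2m\la\ddot Lw_{m-1},w\ra+2\la Z,R\ra\\
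&=(2m+1)\la\dot Lw,w\ra+O(\Theta^{2D-3/2}).
\end{aligned}
\end{equation}
In particular $|\dot Q|\lesssim Q+C_0$, so that
\begin{equation}\label{Exp}
\Theta(t)\le Ce^{Ct}\Theta(0).
\end{equation}

\subsection{Virial Identity}
Now let $u$ be a zonal solution of \eqref{EQ}. We show that $\la\dot Lw,w\ra$ is a multiple of $\la Lw,w\ra$, up to a time derivative and terms of lower order. Let
$$
\ell(t)=\int\lambda\,d\theta,\qquad\xi=\frac1\lambda\int_0^\theta\Big(\frac{\dot\ell}{\ell}\lambda-\dot\lambda\Big)d\theta',\qquad X=\xi\partial_\theta .
$$
Here $\ell$ is the length of a meridian if $d=2$, and the perimeter if $d=1$. The integrand defining $\xi$ has total integral zero. If $d=2$, it also extends to an even $2\pi$-periodic function of $\theta$. So $\xi$ is periodic, and it is odd if $d=2$. Thus $X$ is a zonal vector field on $\Sp$, regular at the poles. Since $\sigma\ge50$, both $X$ and $\dot X$ are bounded in $C^{12}$. The flow of $X$ keeps the normalized arclength fixed.

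\begin{proposition}\label{Virial}
There are zonal functions $g_1,g_2$, bounded in $C^{10}$ together with their time derivatives, such that $g_1+g_2=\dv X$ and the following holds. For every zonal $w=(p,q)\in\X^1$, with $w'=(Xp+g_1p,\,Xq+g_2q)$,
$$
\la\dot Lw,w\ra=-\frac{3\dot\ell}{2\ell}\la Lw,w\ra+2\la Lw,w'\ra+O\big(\|w\|_0\|w\|_{-1/2}\big).
$$
\end{proposition}
\begin{proof}
We may take $w$ smooth. We write $\equiv$ for equality up to the stated error, and note that $\|w\|_{-1/2}\simeq\|p\|_{H^{1/2}}+\|q\|_{L^2}$. For zonal $p$, we have $S\nabla p=k\nabla p$ with $k=\rho^{1-d}\lambda^{-3}$. With $\gamma=\rho^{d-1}$ as in \eqref{Aeta},
\begin{equation}\label{kg}
k\gamma=\lambda^{-3}.
\end{equation}
For functions $\nu_1,\nu_2$, put
$$
\mathcal{E}[\nu_1,\nu_2]=\int\nu_1k|\nabla p|^2+\la\nu_2\gamma|\nabla|\psi,\psi\ra,\qquad\psi=q-\bb p .
$$
In \eqref{Hess}, the terms with $\mathfrak{c}$ and $\vv$ are $\equiv0$, after an integration by parts. The same holds for their time derivatives at fixed $w$, and for $\la G\psi,\dot\bb p\ra$. So \eqref{Z1}, and \eqref{Z2} with $A'=\dot A$, give
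\begin{equation}\label{LL}
\la Lw,w\ra\equiv\mathcal{E}[1,1],\qquad\la\dot Lw,w\ra\equiv\mathcal{E}[\dot k/k,\dot\gamma/\gamma].
\end{equation}

We next compute $\la Lw,w'\ra$ by polarizing \eqref{Hess}. Write $w'=(p',q')$. Then
$$
\psi':=q'-\bb p'=X\psi+g_2\psi+\big(X\bb+(g_2-g_1)\bb\big)p,
$$
and the last term contributes $\equiv0$. Put $U=\vv\cdot\nabla$. The highest order part of $\int(pU\psi'+p'U\psi)$ is
$$
\int\big(pUX\psi+(Xp)U\psi\big)=\int p\big([U,X]-(\dv X)U\big)\psi\equiv0 .
$$
Its other parts, and $\int\mathfrak{c}pp'$, are also $\equiv0$. Another integration by parts gives
$$
2\int k\nabla p\cdot\nabla p'\equiv\int\alpha_1k|\nabla p|^2,\qquad\alpha_1=2\xi_\theta-\dv X-X\log k+2g_1 .
$$

It remains to treat $\la G\psi,X\psi\ra$. Let $\Phi$ be the critical extension of $\psi$. Since $X\Phi$ extends $X\psi$, we have $2\la G\psi,X\psi\ra=2\mathcal{Q}_A(\Phi,X\Phi)$. Integrating by parts in $x$, this equals $\mathcal{Q}_{A'}(\Phi,\Phi)$ with
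$$
A'=\big(-Xa,\ [Y,X],\ 2\xi_\theta b-Xb\big)-(\dv X)A .
$$
Differentiating $\gamma^2=ab-Y\cdot Y$ in this direction gives $\gamma'=(\xi_\theta-\dv X)\gamma-X\gamma$. By Lemma \ref{Zonal},
$$
2\la G\psi,\psi'\ra\equiv\la\alpha_2\gamma|\nabla|\psi,\psi\ra,\qquad\alpha_2=\xi_\theta-\dv X-X\log\gamma+2g_2 .
$$
Altogether, $2\la Lw,w'\ra\equiv\mathcal{E}[\alpha_1,\alpha_2]$.

Whenever $g_1+g_2=\dv X$, identity \eqref{kg} and the definition of $\xi$ give
$$
\alpha_1+\alpha_2=\frac{3(\lambda\xi)_\theta}{\lambda}=\frac{3\dot\ell}{\ell}-\frac{3\dot\lambda}{\lambda}=\frac{3\dot\ell}{\ell}+\frac{\dot k}{k}+\frac{\dot\gamma}{\gamma}.
$$
Choose $g_1$ so that $\alpha_1=\dot k/k+3\dot\ell/2\ell$. Then $\alpha_2=\dot\gamma/\gamma+3\dot\ell/2\ell$, and the proposition follows from \eqref{LL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Growth}]
For $w=w_m=(p,q)$, define
$$
\mathcal{M}=\int_\Sp(Xp+g_1p)\,q .
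$$
The bilinear form behind $\mathcal{M}$ is bounded both on $\X^0\times\X^{-1/2}$ and on $\X^{-1/2}\times\X^0$. The same holds with $\dot X,\dot g_1$ in place of $X,g_1$. By \eqref{Sizes}, $\mathcal{M}=O(\Theta^{2D-1/2})$, and in computing $\dot{\mathcal{M}}$ we may replace $\dot w$ by $JLw$ with an error of the same size. The removal of the mean in $J$ costs only $O(\|w\|_0\|p\|_{L^2})$. The transpose of $X+g_1$ is $-(X+g_2)$, so
$$
\dot{\mathcal{M}}=-\la Lw,w'\ra+O(\Theta^{2D-1/2}).
$$
Now set
$$
E=\ell^{3(2m+1)/2}\big(Q+(4m+2)\mathcal{M}\big).
$$
By \eqref{Qdot} and Proposition \ref{Virial}, all terms of size $\Theta^{2D}$ in $\dot E$ cancel, and $|\dot E|\lesssim\Theta^{2D-1/2}$. Since $\ell\simeq1$, we have $E+C_1\simeq\Theta^{2D}$ for a large constant $C_1$. So $(E+C_1)^{1/4D}$ has bounded derivative, and $\Theta(t)\lesssim(1+t)^2$. The theorem follows from $\|u\|_\mu\le\delta\Theta^{\mu-\sigma}$.
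\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{Main}]
By the symmetry $(\eta,\phi)(t)\mapsto(\eta,-\phi)(-t)$, it suffices to consider $[0,T]$ with $T=\eps^{-N}$. Fix $m$ as above. Take $\delta\le\delta_0$ so small that Theorem \ref{Growth} holds for $m$, and \eqref{Exp} holds for $m+6$. Take $s\ge s_1+9$ so large that Theorem \ref{Cond} holds with $2N+1$ in place of $N$.

Let $u^{(l)}$ solve the Galerkin system with datum $\Pi_{\le l}u_0$. It is zonal, by rotation invariance and uniqueness for ordinary differential equations. Let $T_l$ be the first time at which $\|u^{(l)}\|_\sigma=\delta$, or $T_l=T$ if this does not happen on $[0,T]$. By \eqref{Exp}, on $[0,T_l]$ the functions $u^{(l)}$ are bounded in $\X^{s_1+9}$, and their time derivatives are bounded in $\X^{s_1+7}$. These bounds depend on $T$ but not on $l$.

Extend $u^{(l)}$ by a constant after $T_l$. Along a subsequence, $T_l\to T_*$ and $u^{(l)}\to u$ in $C([0,T];\X^{s_1+6})$. On $[0,T_*]$, the limit is a zonal solution of \eqref{EQ} with $\|u\|_\sigma\le\delta$. It is centered, because $u_0$ is. For small $\eps$, Theorem \ref{Growth} gives
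$$
\|u(t)\|_{\sigma+1}\le C(1+T)^2\le\eps^{-2N-1}.
$$
Theorem \ref{Cond} then gives $\|u\|_\sigma\le\eps^{1-\kappa}<\delta/2$ on $[0,T_*]$. Since $u^{(l)}(T_l)\to u(T_*)$ in $\X^\sigma$, we must have $T_l=T$ for large $l$. Hence $T_*=T$. The bound in $\X^0$ is \eqref{Energy}.

For uniqueness, let $u$ and $\tilde u$ be two solutions that are small in $\X^\sigma$, and let $w=u-\tilde u$. Then $\dot w=J\bar Lw$, where $\bar L=\int_0^1L(\tilde u+\tau w)\,d\tau$. The quantity $\la\bar Lw,w\ra+\|\Pi_1w\|_0^2$ is comparable to $\|w\|_0^2$, and its derivative is $O(\|w\|_0^2)$. Gronwall's inequality and a continuity argument show that two solutions with the same datum coincide.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} T. Alazard and P. Baldi, \emph{Gravity capillary standing water waves}, Arch. Ration. Mech. Anal. 217 (2015).
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, \emph{On the water-wave equations with surface tension}, Duke Math. J. 158 (2011).
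\bibitem{BJL} P. Baldi, V. Julin and D. A. La Manna, \emph{Liquid drop with capillarity and rotating traveling waves}, arXiv:2408.02333.
\bibitem{BJL2} P. Baldi, V. Julin and D. A. La Manna, \emph{On the Dirichlet-Neumann operator for nearly spherical domains}, arXiv:2603.27865.
\bibitem{BBGI} D. Bambusi, J. Bernier, B. Gr\'ebert and R. Imekraz, \emph{Almost global existence for Hamiltonian PDEs on compact manifolds}, arXiv:2502.17969.
\bibitem{BFG} J. Bernier, E. Faou and B. Gr\'ebert, \emph{Long time behavior of the solutions of NLW on the $d$-dimensional torus}, Forum Math. Sigma 8 (2020).
\bibitem{BD} M. Berti and J.-M. Delort, \emph{Almost Global Solutions of Capillary-Gravity Water Waves Equations on the Circle}, Springer, 2018.
\bibitem{BFF} M. Berti, R. Feola and L. Franzoi, \emph{Quadratic life span of periodic gravity-capillary water waves}, Water Waves 3 (2021).
\bibitem{BFP} M. Berti, R. Feola and F. Pusateri, \emph{Birkhoff normal form and long time existence for periodic gravity water waves}, Comm. Pure Appl. Math. 76 (2023).
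\bibitem{BMM} M. Berti, A. Maspero and F. Murgante, \emph{Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, Ann. PDE 10 (2024).
\bibitem{BG} K. Beyer and M. G\"unther, \emph{On the Cauchy problem for a capillary drop. Part I: irrotational motion}, Math. Methods Appl. Sci. 21 (1998).
\bibitem{BZ} E. Bombieri and U. Zannier, \emph{On the number of rational points on certain elliptic curves}, Izv. Math. 68 (2004).
\bibitem{Ch} S. Choi, \emph{Number of integral points on quadratic twists of elliptic curves}, arXiv:2509.03274.
\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007).
\bibitem{De} J.-M. Delort, \emph{Quasi-linear perturbations of Hamiltonian Klein-Gordon equations on spheres}, Mem. Amer. Math. Soc. 234 (2015).
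\bibitem{FMM} R. Feola, R. Montalto and F. Murgante, \emph{Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{The lifespan of small data solutions in two dimensional capillary water waves}, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{IP} A. D. Ionescu and F. Pusateri, \emph{Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).
\bibitem{Ka} E. Kartashova, \emph{Nonlinear resonances of water waves}, arXiv:0905.0050.
\bibitem{LS} G. La Scala, \emph{Two-dimensional capillary liquid drop: Craig-Sulem formulation on $\mathbb{T}^1$ and bifurcations from multiple eigenvalues of rotating waves}, arXiv:2505.11650.
\bibitem{MW} G. Moon and Y. Wu, \emph{Global bifurcation of steady surface capillary waves on a 2D droplet}, arXiv:2407.16794.
\bibitem{NB} R. Natarajan and R. A. Brown, \emph{Quadratic resonance in the three-dimensional oscillations of inviscid drops with surface tension}, Phys. Fluids 29 (1986).
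\bibitem{Ne} G. Nenciu, \emph{Adiabatic theory: stability of systems with increasing gaps}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 67 (1997).
\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017).
\bibitem{Sh1} C. Shao, \emph{Longtime dynamics of irrotational spherical water drops: initial notes}, arXiv:2301.00115.
\bibitem{Sh2} C. Shao, \emph{Toolbox of para-differential calculus on compact Lie groups}, arXiv preprint, October 2023.
\bibitem{Sh3} C. Shao, \emph{On the Cauchy problem of spherical capillary water waves}, Forum Math. 38 (2026); arXiv:2310.07113.
\bibitem{SZ} J. Shatah and C. Zeng, \emph{Geometry and a priori estimates for free boundary problems of the Euler equation}, Comm. Pure Appl. Math. 61 (2008).
\bibitem{Si} J. H. Silverman, \emph{The Arithmetic of Elliptic Curves}, 2nd ed., Springer, 2009.
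\bibitem{Ta} M. E. Taylor, \emph{Pseudodifferential Operators and Nonlinear PDE}, Birkh\"auser, 1991.
\end{thebibliography}

\end{document}
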